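\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}

\theoremstyle{change}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{nothing}[theorem]{}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\hfill$\square$\bigskip}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\IBr}{\mathrm{IBr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
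\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}

\title{Simple modules in blocks, sectional rank, and the Malle--Robinson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $G$ be a finite group, and let $b$ be a block of $kG$ whose defect groups have sectional rank $s$. Malle and Robinson conjectured that $kGb$ has at most $p^s$ simple modules. We first show that, for every odd $p$, this number is at most $p^{\kappa s}$, where $\kappa$ is an {\em absolute constant}.

Next, we prove the {\em Malle--Robinson conjecture for all sufficiently large primes}, with the optimal bound $p^s-1$ for $s\ge1$. This second result uses Alperin's blockwise weight conjecture, a proof of which was announced in 2026.

Finally, we deduce bounds for the multiplicities of simple diagonal $p$-permutation functors in block functors, and a {\em finiteness theorem} for blocks of profinite groups with a defect group of finite rank.
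\end{abstract}

{\small\noindent{\bf Keywords:} block, simple module, sectional rank, fusion system, weight conjecture.\\
{\bf MSC2020:} 20C20, 20C33, 20D20, 20E45.}

\section{Introduction}

One of the oldest themes of block theory is to bound the invariants of a block in terms of a defect group. Let $k$ be an algebraically closed field of characteristic $p>0$, let $b$ be a block idempotent of a finite group algebra $kG$, with defect group $D$, and let $l(b)$ be the number of simple $kGb$-modules. The theorem of Brauer and Feit \cite{BF} gives $l(b)\le\frac14|D|^2+1$. This is the quantitative input in the finiteness theorem of Bouc and Y\i lmaz for functorial equivalence of blocks \cite[Theorem~10.6]{BY}. In their theory, $l(b)$ is the multiplicity of the simple functor $S_{1,1,\FF}$ in the functor attached to $b$, and the other multiplicities are read off from the simple modules of the blocks of centralizers of $p$-subgroups.

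The order of $D$ is however a poor measure of $l(b)$. For instance, if $D$ is cyclic, then $l(b)\le p-1$, however large $D$ may be. Let $s(D)$ denote the {\em sectional rank} of $D$, that is, the largest rank of an elementary abelian quotient of a subgroup of $D$. Malle and Robinson \cite{MR} conjectured that
$$l(b)\le p^{s(D)}$$
for every block of every finite group. They proved this for $p$-solvable groups, using the solution of the $k(GV)$-problem, and for large families of blocks of quasi-simple groups. Further blocks of exceptional groups of Lie type were studied by Hollenbach \cite{Ho}. A version for fusion systems is \cite[Conjecture~2.2]{KLLS}. For abelian $D$, the inequality follows from Alperin's weight conjecture and the $k(GV)$-theorem. For arbitrary blocks we know of no earlier bound for $l(b)$ that depends only on $p$ and $s(D)$. Finiteness statements for a fixed defect group, such as Donovan's conjecture, give none, since infinitely many $p$-groups share each positive sectional rank.

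Our results are the following.
\begin{itemize}
\item There is an absolute constant $\kappa$ such that $l(b)\le p^{\kappa s(D)}$ for {\em every odd prime} $p$ and every block (Theorem~\ref{odd}).
\item There is an integer $p_0$ such that the {\em Malle--Robinson conjecture holds for all primes $p\ge p_0$}. More precisely, $l(b)\le p^{s(D)}-1$ if $D\neq1$ (Theorem~\ref{main}). This bound is attained for every value of $s(D)$.
\item The same bounds control the {\em multiplicities of simple functors} in the diagonal $p$-permutation functor of a block (Corollary~\ref{functors}).
\item For odd $p$, a block of a {\em profinite group} whose defect groups have finite rank has only {\em finitely many simple modules} (Corollary~\ref{profinite}).
\end{itemize}

The proofs depend on the classification of finite simple groups. Theorem~\ref{main} also uses Alperin's blockwise weight conjecture \cite{Al}, for which a proof is given in the recent preprint \cite{OAI}. It enters only through Proposition~\ref{weights}, and we state it as a hypothesis wherever it is needed. Theorem~\ref{odd} does not use it. We do not compute $p_0$, we do not obtain the sharp bound for small primes, and we do not treat $p=2$.

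The main obstacle is that the bound $p^{s(D)}$ leaves no room for the outer automorphisms of the components of $G$, or for permutations of these components. Using weights, we remove the components whose fusion system has a non-central normal subgroup. For large $p$, the remaining ones have far fewer simple modules than the conjecture allows, with the single exception of the quotients of $\SL_3(p^f)$. Their outer automorphism groups can be arbitrarily large compared with the defect group, but most outer automorphisms act as inner automorphisms of the block algebra, and these cost nothing.

Sections 2 to 5 contain the tools. Section~2 collects inequalities for class numbers, and Section~3 applies them to linear groups. Section~4 concerns automorphisms that are inner on a block, and Section~5 concerns normal subgroups of fusion systems. Blocks of classical groups are studied in Section~6, and those of arbitrary quasi-simple groups in Section~7. The two main theorems are proved in Section~8, and Section~9 gives the applications.

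\section{Class numbers}

Groups are finite, except in Corollary~\ref{profinite}. A block is a block idempotent over $k$, and $\IBr(b)$ is the set of isomorphism classes of simple modules in $b$. The letter $C$ stands for absolute constants, which may change from line to line. We say that $p$ is {\em large} if it exceeds a suitable absolute constant. The sectional rank does not increase on passing to sections, it is additive on direct products, and $s(P)\le s(Q)+s(P/Q)$ for $Q\unlhd P$.

\begin{nothing}\label{counting}
{\rm (a)} Let $\kk(X)$ be the number of conjugacy classes of a group $X$, and $l(X)$ the number of its $p$-regular classes. The integer $|X|\,l(X)$ counts the commuting pairs $(g,h)$ with $g$ $p$-regular. So $l(Y)\le|X:Y|\,l(X)$ for $Y\le X$. For a finite $X$-set $\Omega$, put
$$l(\Omega,X)=\sum_{\omega\in[X\backslash\Omega]}l(X_\omega),\qquad \kk(\Omega,X)=\sum_{\omega\in[X\backslash\Omega]}\kk(X_\omega).$$
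If $\Omega'\to\Omega$ is a map of $X$-sets whose fibres have at most $n$ elements, then $l(\Omega',X)\le n\,l(\Omega,X)$. In particular $l(\Omega,X)\le|\Omega|\,l(X)$. The same holds with $\kk$ in place of $l$.

\smallskip
{\rm (b)} Let $N\unlhd G$. The simple $kG$-modules over $\varphi\in\IBr(N)$ correspond to the simple modules of a twisted group algebra of $G_\varphi/N$, so there are at most $l(G_\varphi/N)$ of them. Hence, if the block $b$ of $G$ covers the $G$-stable block $c$ of $N$, then
$$l(b)\le l(\IBr(c),G/N)\le l(c)\,l(G/N).$$
In the same way one obtains the inequalities of Nagao and Gallagher \cite{Ga}:
$$l(G)\le l(N)\,l(G/N),\qquad \kk(G)\le\kk(\Irr(N),G/N)\le\kk(N)\,\kk(G/N).$$
In particular $l(X)\le|X|_{p'}$ if $X$ is solvable.

\smallskip
{\rm (c)} Suppose that $y$ normalizes $X$. Let $\kk_y(X)$ be the number of $y$-stable irreducible characters of $X$. It equals the number of orbits of $X$ on the coset $Xy$. We have $\kk_y(X)\le\kk(X)$, and $\kk_y(X)=|C_X(y)|$ if $X$ is abelian. If $K\unlhd X$ is $y$-stable, then
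$$\kk_y(X)\le\kk_y(X/K)\cdot\max_{x\in X}\kk_{xy}(K).$$
Indeed, every $X$-orbit lying over the $X/K$-orbit of $xy$ meets the coset $Kxy$.
\end{nothing}

\begin{lemma}\label{perm}
Let $Y\le S_n$, and let $\gamma(y)$ be the number of cycles of $y\in Y$. Then $\kk(Y)\le2^{n-1}$, and for every finite $Y$-set $\Omega$
$$\kk(\Omega,Y)\le\frac1{|Y|}\sum_{y\in Y}|\Omega^y|\,4^{\,n-\gamma(y)}.$$
\end{lemma}
\begin{proof}
The first assertion is proved in \cite{LP}. Together with \ref{counting}(b), it gives $\kk(Y)\le2^{n-o}$, where $o$ is the number of orbits of $Y$. The average number of fixed points of an element of $Y$ is $o$, so the average of $\gamma(y)$ is at most $(n+o)/2$. By convexity, the average of $4^{n-\gamma(y)}$ is at least $2^{n-o}\ge\kk(Y)$. Now apply this to each stabilizer $Y_\omega$ and sum over the orbits.
\end{proof}

\section{Linear groups}

Liebeck and Pyber \cite{LP} proved that $\kk(H)\le|V|^{10}$ for every completely reducible subgroup $H$ of $\GL(V)$, where $V$ is a finite vector space. For large $p$ we need the exponent $1$. Related bounds are in \cite{GM}. The use of twisted class numbers for imprimitive groups follows an idea of Keller \cite{Ke}.

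We quote the following from Fulman and Guralnick \cite[Theorem~1.1 and Corollary~1.2]{FG}. An almost simple group whose socle is of Lie type, of untwisted rank $r$ over $\FF_q$, has at most $100q^r$ classes, and $\kk(\SL_m(q))\le q^{m-1}+68q^{m-2}$. We also use the classical inequality $\kk(\GL_m(q))<q^m$.

\begin{lemma}\label{primitive}
Let $p$ be large, and let $Y$ be an irreducible primitive linear group on a finite $\FF_p$-space $U$. Then one can write $U=\FF_q^m$, with $q=p^f$ and $Y\le\Gamma\mathrm{L}_m(q)$, so that the following holds for $Y_0=Y\cap\GL_m(q)$, for $Z=Y\cap\FF_q^\times$, and for every subnormal subgroup $X$ of $Y_0/Z$.

\smallskip
{\rm (i)} $\kk(X)\le Cq^{m-1}$.

\smallskip
{\rm (ii)} If $m\ge2$ and $Y_0$ does not contain $\SL_m(q)$, then $\kk(X)\le Cq^{m-3/2}$.
\end{lemma}
\begin{proof}
Let $\FF_q$ be maximal among the subfields of $\End(U)$ normalized by $Y$. If $N\le Y_0$ is normal in $Y$, then the algebra $\FF_q[N]$ is semisimple. Its centre is a field by primitivity, and this field is $\FF_q$ by maximality. So $\FF_q[N]$ is a matrix algebra over $\FF_q$. In particular $N$ is scalar if it is abelian.

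The usual description of $F^*(Y_0)$ follows. It is the central product of $Z$ and of $n\ge0$ {\em factors}. A factor is either a component of $Y_0$, or a non-scalar group $R=O_\ell(Y_0)$, with $R/Z(R)$ elementary abelian. The factors span commuting matrix algebras over $\FF_q$, of degrees $m_1,\dots,m_n\ge2$. Thus $m_1\cdots m_n\le m$. For a factor $R$ of degree $m_j$ we have $|R/Z(R)|=m_j^2$.

Let $Y_1$ be the subgroup of $Y_0$ normalizing all factors, and let $A_j$ be the group of automorphisms that it induces on the $j$-th factor. Since $C_{Y_0}(F^*(Y_0))=Z$, the group $Y_1/Z$ embeds in $A_1\times\dots\times A_n$. Filtering $X$ by the kernels of the projections, and using Lemma~\ref{perm}, we get
$$\kk(X)\le2^nc_1\cdots c_n,$$
where $c_j$ is the largest class number of a subnormal subgroup of $A_j$.

If the factor is nilpotent, then $|A_j|\le C^{m_j}$. The same is true for sporadic components, and for components of Lie type in characteristic other than $p$, by the bounds of Landazuri and Seitz \cite[Section~5.3]{KL}. For an alternating component of degree $d\ge9$ we have $d\le m_j+2$, so $c_j\le2^{m_j+2}$. In all these cases $c_j\le C^{m_j}\le C^2q^{m_j-2}$, as $p$ is large.

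Suppose that the factor is of Lie type, of untwisted rank $r$ over the field with $q_0=p^e$ elements. A non-trivial subnormal subgroup of $A_j$ is almost simple, so $c_j\le100q_0^r$. Put $u=e/\gcd(e,f)$, so that $q_0\le q^u$. The factor has an absolutely irreducible module of dimension $m_j$ over $\FF_q$. By Steinberg's tensor product theorem, this module has at least $u$ non-trivial tensor factors, whence $m_j\ge(r+1)^u$ (see \cite[Section~5.4]{KL}). Therefore $q_0^r\le q^{m_j-2}$, unless $u=1$ and $m_j=r+1$. In the latter case the factor is a special linear or unitary group on its natural module. Then either it is $\SL_{m_j}(q)$, or $q_0\le q^{1/2}$ and $q_0^r\le q^{m_j-3/2}$.

Thus $c_j\le Cq^{m_j-1}$ in all cases, and $c_j\le Cq^{m_j-3/2}$ unless the factor is $\SL_{m_j}(q)$. This proves the lemma for $n\le1$. If $n\ge2$, then $\sum_j(m_j-1)\le m-n$, so $\kk(X)\le(2C)^nq^{m-n}\le(2C)^2q^{m-2}$.
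\end{proof}

\begin{proposition}\label{linear}
Let $p$ be large, let $V\ne0$ be a finite $\FF_p$-space, and let $H\le\GL(V)$ with $O_p(H)=1$. Then $\kk(H)<|V|$.
\end{proposition}
\begin{proof}
We use induction on $\dim V$. The group $H$ is faithful on the sum of the composition factors of $V$, so we may assume that $V$ is semisimple. If $V=V_1\oplus V_2$ is a proper decomposition, then $H/C_H(V_1)$ and $C_H(V_1)$ are faithful and completely reducible on $V_1$ and $V_2$, respectively, and we conclude by \ref{counting}(b). So let $V$ be simple.

Suppose first that $H$ is primitive, and apply Lemma~\ref{primitive} with $Y=H$. In the situation of Part~(ii), we get $\kk(H)\le(q-1)f\cdot Cq^{m-3/2}<q^m$. Otherwise $\SL_m(q)\le Y_0\le\GL_m(q)$, where possibly $m=1$. Then $\kk(Y_0)<q^m$. This is known for $m=1$ and for $Y_0=\GL_m(q)$, and in the other cases
$$\kk(Y_0)\le\tfrac12(q-1)(q^{m-1}+68q^{m-2})<q^m.$$
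So assume that $H\ne Y_0$. An element $y\in H\setminus Y_0$ acts on $Z$ as a non-trivial field automorphism. By \ref{counting}(c), we have $\kk_y(Y_0)\le Cq^{m-1}\cdot q^{1/2}$. The group $H/Y_0$ is cyclic of order at most $f$. Separating the regular orbits of this group on $\Irr(Y_0)$ from the others, we obtain
$$\kk(H)\le\tfrac12\kk(Y_0)+Cf^2q^{m-1/2}<q^m.$$

Suppose now that $H$ permutes the summands of $V=U_1\oplus\dots\oplus U_n$, with $n\ge2$ maximal. Let $N$ be the kernel of this permutation action. The stabilizer of $U=U_1$ induces on it a primitive irreducible group $Y$. Let $q$, $f$, $m$ and $Z$ be as in Lemma~\ref{primitive}, and transport the $\FF_q$-structure to all $U_i$. By \ref{counting}(b) and Lemma~\ref{perm}, it is enough to show that
$$\kk_y(N)\,4^{\,n-\gamma(y)}<|V|\qquad\text{for all }y\in H.$$
Order the cycles of $y$, and filter $N$ by the kernels of its actions on the first cycle, the first two cycles, and so on. The quotient $X$ belonging to a cycle of length $r$ is faithful on the sum of the corresponding $r$ summands. It induces a subnormal subgroup of $Y$ on each of them. By \ref{counting}(c), it remains to see that $4^{r-1}\kk_{y'}(X)<|U|^r$ for all $y'\in Ny$.

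If $r=1$, then $O_p(X)=1$, and this is the induction hypothesis. Let $r\ge2$, and let $X_0$ be the subgroup of $X$ acting by scalars of $\FF_q$ on each summand. The group $X/X_0$ has a series with $r$ factors, each isomorphic to a subnormal subgroup of $Y/Z$. So $\kk(X/X_0)\le(Cfq^{m-1})^r$. An element of $X_0$ that commutes with an element of $Ny$ is determined by its action on one summand. Hence
$$4^{r-1}\kk_{y'}(X)\le4^r(Cfq^{m-1})^r\,q\le q^{mr}\big(4Cfq^{-1/2}\big)^r<|U|^r,$$
as required.
\end{proof}

\section{Inner actions on blocks}

\begin{nothing}\label{setting}
Let $N\unlhd G$, let $c$ be a $G$-stable block of $N$, and let $b$ be a block of $G$ covering $c$. We refer to \cite{Li} for the standard facts used below.

\smallskip
{\rm (a)} Choose a maximal $b$-Brauer pair $(D,e_D)$, and write $(Q,e_Q)\le(D,e_D)$ for $Q\le D$. Then $T=D\cap N$ is a defect group of $c$. The idempotent $e_T$ is a block of $N_G(T,e_T)$ with defect group $D$. By the Fong--Reynolds theorem, it covers a $D$-stable block $f$ of $C_N(T)$. Since $\Br_T(c)e_T=e_T$, the pair $(T,f)$ is a maximal $c$-Brauer pair. We have $G=N\,N_G(T,f)$, and $E=N_N(T,f)/TC_N(T)$ is a $p'$-group.

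\smallskip
{\rm (b)} Let $G[c]$ be the normal subgroup of the elements of $G$ that induce an inner automorphism on the block algebra of $c$ over a large complete discrete valuation ring with residue field $k$. These elements act as inner automorphisms of $kNc$. Dade determined this group (\cite[Corollary~12.6]{Da}, see also \cite[Theorem~3.13]{Mu}): there is a homomorphism
$$\omega:C_G(T)\cap N_G(T,f)\to\Hom(E,k^\times)\qquad\text{such that}\qquad G[c]=N\ker\omega.$$
It follows that
$$D\cap G[c]=TC_D(T).$$
Indeed, $\omega$ is trivial on $p$-elements. Conversely, an element of $D\cap G[c]$ acts on $T$ like an element of $N_N(T,f)$, and this automorphism is inner because $E$ is a $p'$-group.
\end{nothing}

The next lemma is in essence contained in \cite{Da}.

\begin{lemma}\label{inner}
In the setting of~\ref{setting}, suppose that $G=G[c]$. Then there is a block $\beta$ of a central extension of $G/N$ by a $p'$-group with the following properties.

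\smallskip
{\rm (i)} Each $\varphi\in\IBr(c)$ is $G$-stable and lies under exactly $l(\beta)$ elements of $\IBr(b)$.

\smallskip
{\rm (ii)} The defect groups of $\beta$ are isomorphic to subgroups of $D/T$.
\end{lemma}
\begin{proof}
Put $A=kGc$, $A_1=kNc$ and $Z=Z(A_1)$, and let $B$ be the centralizer of $A_1$ in $A$. By hypothesis, $B$ is a crossed product of $Z$ and $G/N$, and $A\cong A_1\otimes_ZB$. So $A$ and $B$ have the same centre. The quotient $\bar B=B/J(Z)B$ is a twisted group algebra of $G/N$. Its central idempotents lift to central idempotents of $B$, by Nakayama's lemma over $Z$. Hence $b$ corresponds to a block $\beta$ of $\bar B$, which we view as a block of a central $p'$-extension of $G/N$. Since
$$A/J(A_1)A\cong A_1/J(A_1)\otimes_k\bar B,$$
the simple modules in $b$ are the $\varphi\otimes\psi$, for $\varphi\in\IBr(c)$ and $\psi\in\IBr(\beta)$. This proves (i).

We have $\End_{kN}(\varphi\otimes\psi)\cong\End_k(\psi)$ as $G/N$-algebras. As $\varphi\otimes\psi$ is relatively $DN$-projective, Higman's criterion shows that $\psi$ is relatively $DN/N$-projective. If $\psi$ has height zero, its vertices are defect groups of $\beta$. This proves (ii).
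\end{proof}

For a block $c$ of a quasi-simple group $L$, let $\Gamma(L,c)$ be the quotient of the stabilizer $\Aut(L)_c$ by the subgroup of the automorphisms that are inner on the block algebra, in the sense of \ref{setting}(b). This is a section of $\Out(L/Z(L))$. So it has a subnormal series with at most five cyclic factors.

\begin{lemma}\label{gamma}
Let $T$ be a defect group of $c$, and let $\varepsilon$ be the largest order of a $p'$-automorphism of $T$ induced by an automorphism of $L$. Then
$$|\Gamma(L,c)|_{p'}\le\varepsilon^{10}\le p^{10s(T)}.$$
\end{lemma}
\begin{proof}
By the Frattini argument, a $p'$-element of $\Gamma(L,c)$ is represented by a $p'$-automorphism $\sigma$ that stabilizes a maximal Brauer pair $(T,f)$. Let $m\le\varepsilon$ be its order on $T$, and apply \ref{setting}(b) to $L\rtimes\langle\sigma\rangle$. The order of $\omega(\sigma^m)$ divides the exponent of $E/[E,E]$, which is at most $\varepsilon$. So the $p'$-elements of $\Gamma(L,c)$ have order at most $\varepsilon^2$, and the first inequality follows. For the second, note that a $p'$-automorphism of $T$ acts faithfully on $T/\Phi(T)$, and that an element of $\GL_s(p)$ has order at most $p^s$.
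\end{proof}

\section{Normal subgroups of fusion systems}

We use the terminology of \cite{AKO}. Recall from \cite[Proposition~I.4.6]{AKO} that a subgroup is normal in a saturated fusion system if and only if it has a central series consisting of strongly closed subgroups.

In the setting of~\ref{setting}, let $\calF_b$ and $\calF_c$ be the fusion systems on $D$ and $T$ defined by $(D,e_D)$ and $(T,f)$. In general $\calF_c$ is not a subsystem of $\calF_b$, as Kessar and Stancu observed \cite{KS}. The proof of Part~(i) below follows their method.

\begin{lemma}\label{Op}
{\rm (i)} We have $O_p(\calF_c)\le O_p(\calF_b)$.

\smallskip
{\rm (ii)} If $G/N$ is abelian, then $O_p(\calF_b)\cap N\le O_p(\calF_c)$.
\end{lemma}
\begin{proof}
For $Q\le T$, write $(Q,f_Q)\le(T,f)$. We claim that $e_Qf_Q\ne0$. This holds for $Q=T$. If it holds for $R$, and if $Q\unlhd R$, then $\Br_R(e_Qf_Q)e_Rf_R=e_Rf_R\ne0$. The claim follows by induction.

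\smallskip
{\rm (i)} The subgroup $T$ is strongly closed in $\calF_b$. Let $Q,R\le T$, and let $g\in G$ satisfy ${}^g(Q,e_Q)=(R,e_R)$. Then $e_R$ covers both ${}^gf_Q$ and $f_R$. After multiplying $g$ by an element of $C_G(R)$, we may assume that ${}^gf_Q=f_R$. Write $g=nx$, with $n\in N$ and $x\in N_G(T,f)$. Then $x$ induces an automorphism of the fusion system $\calF_c$, and $n$ induces a morphism ${}^xQ\to R$ in $\calF_c$. The terms of the upper central series of $O_p(\calF_c)$ are strongly closed in $\calF_c$ and invariant under its automorphisms. So they are strongly closed in $\calF_b$.

\smallskip
{\rm (ii)} A homomorphism $\lambda:G/N\to k^\times$ defines an automorphism $g\mapsto\lambda(g)g$ of $kG$. It commutes with conjugation and with the Brauer homomorphisms, so it acts on the $G$-poset of Brauer pairs.

Let $n\in N$ satisfy ${}^n(Q,f_Q)=(R,f_R)$. Then ${}^ne_Q$ and $e_R$ both cover $f_R$. As $C_G(R)/C_N(R)$ embeds in the abelian group $G/N$, there is a $\lambda$ with ${}^ne_Q=\lambda(e_R)$. Then $\lambda(b)=b$, so $(D,\lambda(e_D))={}^x(D,e_D)$ for some $x\in N_G(D)$. The pairs $(D,e_D)$ and $(D,\lambda(e_D))$ define the same fusion system. Hence $x$ induces an automorphism of $\calF_b$. Moreover ${}^{x^{-1}n}(Q,e_Q)\le(D,e_D)$, so $x^{-1}n$ induces a morphism in $\calF_b$. As in (i), the intersections with $N$ of the terms of the upper central series of $O_p(\calF_b)$ are strongly closed in $\calF_c$.
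\end{proof}

We say that {\em AWC holds for $p$} if Alperin's blockwise weight conjecture holds for all $p$-blocks of all finite groups. This is the main theorem of \cite{OAI}. In terms of fusion systems (see \cite[Section~1]{KLLS}), it says that
$$l(b)=\sum_Qz_Q.$$
Here $Q$ runs over the $\calF_b$-classes of centric radical subgroups of $D$, and $z_Q$ is the number of projective simple modules of the group algebra of $N_G(Q,e_Q)/QC_G(Q)$, twisted by the K\"ulshammer--Puig class. The following consequence is well known.

\begin{proposition}\label{weights}
Suppose that AWC holds for $p$. Let $R=O_p(\calF_b)$ and $H=N_G(R,e_R)$. Then $e_R$ is a block of $H$ with defect group $D$, and $l(b)=l(kHe_R)$.
\end{proposition}
\begin{proof}
The block $e_R$ of $H$ has defect group $D$ and fusion system $N_{\calF_b}(R)=\calF_b$. A centric radical subgroup $Q$ contains $R$, and $N_G(Q,e_Q)$ normalizes $R$. So $N_G(Q,e_Q)\le H$, and $z_Q$ is the same for both blocks.
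\end{proof}

\section{Classical groups}

Let $\pi(e,w)$ be the number of $e$-tuples of partitions of total size $w$. Colouring the parts of a partition gives the first of the inequalities
\begin{equation}\label{pi}
\pi(p,w)\le(2p)^w\quad\text{for all }w,\qquad\pi(p,w)\le2^w4^p\le8^w\quad\text{for }w\ge p.
\end{equation}
For the second, evaluate the generating function $\prod_{i\ge1}(1-x^i)^{-p}$ at $x=1/2$.

\begin{nothing}\label{classical}
In this section $p$ is odd. Let $\bG$ be a simple simply connected algebraic group of classical type and of rank at least $9$, in characteristic different from $p$. Let $F$ be a Frobenius endomorphism, and put $L=\bG^F$. Choose a regular embedding $\bG\le\tilde\bG$ with $\dim Z(\tilde\bG)\le2$, taking $\tilde\bG=\GL_n$ in type $A$. Put $\tilde L=\tilde\bG^F$. Then $\tilde L/L$ is abelian and generated by two elements.

Let $c$ be a block of $L$, and let $\tilde c$ be a block of $\tilde L$ covering it. The Fong--Reynolds correspondent of $\tilde c$ in the stabilizer $\tilde L_c$ has the same defect groups and fusion system as $\tilde c$. We choose $D$ and $T=D\cap L$ as in~\ref{setting} for this correspondent.

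\smallskip
{\rm (a)} The block $\tilde c$ belongs to the Lusztig series of a semisimple $p'$-element $s$ of the dual group. Let $\bH$ be the connected reductive group dual to the centralizer of $s$. By a theorem of Enguehard \cite[Theorem~1.4]{En}, Jordan decomposition associates with $\tilde c$ a unipotent block of $\bH^F$ that has isomorphic defect groups and an isomorphic fusion system. By the basic set theorem of Geck and Hiss \cite{GH}, $l(\tilde c)$ is the number of unipotent characters in this block.

\smallskip
{\rm (b)} Isogenies of $2$-power degree do not affect these data for unipotent blocks. Up to such isogenies, $\bH^F$ is a direct product of a torus, of general linear and unitary groups, and of at most two symplectic or special orthogonal groups. A unipotent block of one of these classical factors has a {\em weight} $w$. Its defect groups are Sylow $p$-subgroups of $C_{p^a}\wr S_w$, for some $a\ge1$. Its unipotent characters correspond to the irreducible characters of $C_e\wr S_w$, for some divisor $e$ of $p-1$, or, in the even-dimensional orthogonal case, possibly to those of a subgroup of index $2$. See \cite{FS1,FS2,BMM,CE94}, and \cite[Section~5]{Ma} for a summary.

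\smallskip
{\rm (c)} Consequently there are positive integers $a_j$ and $w_j$, for $1\le j\le J$, such that:
\begin{itemize}
\item $D=A\times P_1\times\dots\times P_J$, where $A$ is abelian and $P_j$ is a Sylow $p$-subgroup of $C_{p^{a_j}}\wr S_{w_j}$;
\item the abelian group $R=A\times\prod_{w_j<p}P_j$ is normal in $\calF_{\tilde c}$;
\item $l(\tilde c)\le4\prod_j\pi(p,w_j)$.
\end{itemize}
Put $w=\sum_jw_j$. Let $\Lambda=A\times\prod_j(C_{p^{a_j}})^{w_j}$ be the base group of $D$, and let $\Lambda_1$ be its largest elementary abelian subgroup. As an $\FF_pD$-module, $\Lambda_1$ is the sum of a trivial module and the permutation module on the $w$ coordinates. Since $D/T$ is abelian and generated by two elements, we have $[D,D]\le T$ and $|\Lambda_1:\Lambda_1\cap T|\le p^2$. In particular $w\le s(T)+2$.
\end{nothing}

\begin{lemma}\label{descent}
We have $l(c)\le4(w+1)^2\,|\Gamma(L,c)|_{p'}\prod_j\pi(p,w_j)$.
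\end{lemma}
\begin{proof}
Each element of $\IBr(c)$ lies under an element of $\IBr(\tilde c)$. The latter lies over at most $|\tilde L_c:\tilde L_c[c]|$ elements of $\IBr(c)$. The quotient $\tilde L_c/\tilde L_c[c]$ embeds in $\Gamma(L,c)$, which bounds the $p'$-part of its order.

As $\tilde L_c/L$ is abelian, $DL/L$ is its Sylow $p$-subgroup. By \ref{setting}(b), the $p$-part of the order is therefore at most $|D:TZ(D)|$. The group $D$ is a direct product of an abelian group and of groups $C_{p^a}\wr Q$, where $Q$ is a Sylow $p$-subgroup of $S_{p^i}$ and $p\le p^i\le w$. Modulo its centre and its derived subgroup, such a wreath product has exponent dividing $p^i$. So the two-generator abelian group $D/TZ(D)$ has order at most $(w+1)^2$.
\end{proof}

\begin{proposition}\label{classical large}
Let $p$ be large. Let $\bar L$ be a central quotient of $L$, and let $\bar c$ be a block of $\bar L$ with a non-central defect group $\bar T$, such that $O_p(\calF_{\bar c})\le Z(\bar L)$. Then
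$$2\,l(\bar c)\,|\Gamma(\bar L,\bar c)|_{p'}<p^{s(\bar T/Z(\bar T))}.$$
\end{proposition}
\begin{proof}
Let $c$ be the block of $L$ dominating $\bar c$, and keep the notation of~\ref{classical}. Then $l(c)=l(\bar c)$, and $\bar T$ and $\calF_{\bar c}$ are the images of $T$ and $\calF_c$. So $O_p(\calF_c)\le Z(L)$. Automorphisms of $\bar L$ lift to $L$, so $\Gamma(\bar L,\bar c)$ is a section of $\Gamma=\Gamma(L,c)$.

An abelian defect group is normal in its fusion system. Hence $T$ is non-abelian, and
$$W=\sum_{w_j\ge p}w_j\ \ge\ p.$$
By Lemma~\ref{Op}(ii), the group $R\cap L$ is central in $L$, hence cyclic. So $R$ has rank at most $3$. Therefore $w\le W+3$, the rank of $\Lambda$ is at most $W+3$, and (\ref{pi}) gives
\begin{equation}\label{product}
\prod_j\pi(p,w_j)\le(2p)^3\,8^W\le C^W.
\end{equation}

{\em Step 1: $\Lambda_T=\Lambda\cap T$ is characteristic in $T$, and $C_T(\Lambda_T)=\Lambda_T$.} This is an argument of Cabanes \cite{Ca}. An element $x\in T\setminus\Lambda$ has a cycle of length at least $p\ge5$ on the coordinates, so $[\Lambda_1,x,x,x]\ne1$. Since $[\Lambda_1,x]\le\Lambda_T$, we get $[\Lambda_T,x,x]\ne1$. So $x$ does not centralize $\Lambda_T$, and it lies in no abelian normal subgroup of $T$. Thus $\Lambda_T$ is the largest abelian normal subgroup of $T$.

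\smallskip
{\em Step 2: $|\Gamma|_{p'}\le C^W$.} Let $I$ be the general linear, unitary, symplectic or orthogonal group of the natural module. Its derived subgroup $I'$ is the quotient of $L$ by a central subgroup of order at most $2$, so we may view $T$ as a subgroup of $I$. The Sylow $p$-subgroup of $I/I'$ is cyclic. Every automorphism of $L$ acts on $I'$ as a semilinear similarity, possibly composed with duality in the linear case \cite[Theorem~2.1.4]{KL}.

The decomposition of the natural module into homogeneous components for $\Lambda_T$ gives
$$C_I(\Lambda_T)=I_0\times I_1\times\dots\times I_\nu.$$
Here $I_0$ acts on the fixed space. For $i\ge1$, the factor $I_i$ is a general linear or unitary group over an extension field, attached to a non-trivial component or to a dual pair of them. The groups $Z_i=O_p(Z(I_i))$, for $i\ge1$, are cyclic and non-trivial, and their product $Z$ contains $\Lambda_T$. An automorphism of $L$ that normalizes $\Lambda_T$ permutes the $Z_i$.

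By Step~1 we have $N_L(T)\le N_L(\Lambda_T)$. So $T$ is a defect group of a block of $N_L(\Lambda_T)$, by Brauer's first main theorem. It therefore contains the normal $p$-subgroup $Z\cap I'$. Hence $Z\cap I'\le C_T(\Lambda_T)=\Lambda_T$, and $\nu\le W+4$.

Let $\sigma\in\Aut(L)$ induce a $p'$-automorphism of $T$, and let $m\le2^\nu$ be the order of the permutation it induces on the $Z_i$. Then $\sigma^{m(p-1)}$ acts on $Z$ with $p$-power order. So it centralizes $\Lambda_T$. As $\Lambda_T$ is normal and self-centralizing, it centralizes $T$, by coprime action. Thus $\varepsilon\le2^{W+4}p\le C^W$ in Lemma~\ref{gamma}, and Step~2 follows.

\smallskip
{\em Step 3: $s(\bar T/Z(\bar T))\ge W/20$.} The permutation group $D/\Lambda$ moves at least $W/2$ coordinates, and it is the direct product of its transitive constituents. The image of $T$ is a non-trivial normal subgroup, with an abelian quotient generated by two elements. So it has no fixed point on an orbit of length greater than $p$, and it is trivial on at most two orbits of length $p$. Hence $T$ moves at least $\max(p,W/2-2p)\ge W/6$ coordinates. By averaging, some $x\in T$ moves at least $W/12$ of them. Then $(x-1)^2$ has rank at least $(1-2/p)W/12$ on $\Lambda_1$.

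If $v\in\Lambda_1\cap T$ has central image in $\bar T$, then $[v,x]\in Z(L)$, so $[v,x,x]=1$. Therefore the image of $\Lambda_1\cap T$ in $\bar T/Z(\bar T)$ has rank at least $(1-2/p)W/12-2\ge W/20$.

\smallskip
Lemma~\ref{descent}, inequality (\ref{product}) and Step~2 give $2\,l(c)\,|\Gamma|_{p'}\le C^W$. This is less than $p^{W/20}$ for large $p$, and Step~3 completes the proof.
\end{proof}

\section{Quasi-simple groups}

\begin{nothing}\label{families}
Let $p$ be odd, and let $c$ be a block of a quasi-simple group $L$ with defect group $T\neq1$. We leave aside finitely many groups, namely the covers of the sporadic groups, of the Tits group, and of the simple groups with an exceptional Schur multiplier.

\smallskip
{\rm (a)} Let $L/Z(L)$ be alternating. Then $c$ is covered by a block of some weight $w\ge1$ of a symmetric group or of a double cover, and $T$ is isomorphic to a Sylow $p$-subgroup of $S_{pw}$. The characters of the covering block are labelled by partitions or bar partitions with a given core, and each label is used at most twice (see \cite{Ol}). Counting quotients, we get
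$$l(c)\le4\pi(p,w),\qquad s(T)\ge w.$$

{\rm (b)} Let $L$ be a central quotient of $\bG^F$, where $\bG$ is simple and simply connected of rank $r$ in characteristic $p$. Let $q$ be the absolute value of the eigenvalues of $F$ on the character group of a maximal torus. Then $T$ is a Sylow $p$-subgroup \cite[Chapter~6]{CE}. By Steinberg's theorem, $l(c)\le q^r$. The root subgroups of the simple roots give an elementary abelian quotient of $T$ of order $q^r$.

Suppose that $p\ge5$, and write $q=p^f$. Then $|\Out(L)|\le6(r+1)f$. Moreover, if the type of $\bG$ is neither $A_1$ nor $A_2$, then
$$s(T)\ge f\cdot\max(r+1,\,2r-2).$$
To see this, consider the parabolic subgroup attached to the highest root. Its unipotent radical, modulo the highest root subgroup, is a vector group of dimension $2h^\vee-4$, where $h^\vee\ge r+1$ is the dual Coxeter number. This settles the cases $r\ge3$ and $G_2$. In type $C_2$ there is an abelian unipotent radical of dimension $3$.

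\smallskip
{\rm (c)} Let $L$ be of Lie type, of rank at most $8$, in characteristic different from $p$. Then $l(c)\le C$. We recall the argument, which goes back to \cite{GH}; see \cite{CE} for the tools.

Passing to a regular embedding changes $l(c)$ by a factor at most $9$, so consider a block of $\bG^F$, where $\bG$ has connected centre. Its characters lie in Lusztig series $\calE(\bG^F,st)$, where $s$ is a fixed $p'$-element and $t$ is a $p$-element commuting with $s$. Let $\bM^*$ be the smallest Levi subgroup containing the centralizer of $st$. Each character in $\calE(\bG^F,st)$ has the form $\pm R_\bM^\bG(\chi)$, with $\chi\in\calE(\bM^F,st)$. Lusztig induction commutes with restriction to $p$-regular elements. The restriction of $\chi$ does not change if $\chi$ is multiplied by the linear character attached to a $p$-element of $Z(\bM^*)^F$.

Now $t$ lies in an $F$-stable maximal torus of the centralizer of $s$, and there are boundedly many classes of such tori. For each of them there are boundedly many choices of $\bM^*$. There are also boundedly many choices of the coset $tZ(\bM^*)$, because the isolated element $st$ has bounded order modulo $Z(\bM^*)$. Each Lusztig series has bounded size. So the restrictions of the characters of the block to the $p$-regular elements span a space of bounded dimension.
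\end{nothing}

\begin{proposition}\label{qs odd}
Let $p$ be odd, and let $c$ be a block of a quasi-simple group $L$ with defect group $T\ne1$. Then
$$2\,l(c)\,|\Gamma(L,c)|_{p'}\le p^{Cs(T)}.$$
\end{proposition}
\begin{proof}
By Lemma~\ref{gamma}, it is enough to show that $l(c)\le p^{Cs(T)}$. This is clear for the groups left aside in~\ref{families}. For the families considered there, it follows from the bounds given and from (\ref{pi}).

The remaining groups are the central quotients of the groups of Section~6. The kernel has a cyclic Sylow $p$-subgroup, so passing to the cover increases $s(T)$ by at most $1$, and it does not change $l(c)$. For the cover, use Lemmas~\ref{descent} and~\ref{gamma}, inequality (\ref{pi}), and $w\le s(T)+2$.
\end{proof}

\begin{proposition}\label{qs large}
Let $p$ be large. Let $c$ be a block of a quasi-simple group $L$ with a non-central defect group $T$, such that $O_p(\calF_c)\le Z(L)$. Then one of the following holds.

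\smallskip
{\rm (i)} $2\,l(c)\,|\Gamma(L,c)|_{p'}<p^{s(T/Z(T))}$.

\smallskip
{\rm (ii)} $Z(L)$ is a $p'$-group, and $2\,l(c)\,|\Out(L)|<p^{s(T)}$.

\smallskip
{\rm (iii)} $L$ is a central quotient of $\SL_3(p^f)$, and $s(T)\ge2f$.
\end{proposition}
\begin{proof}
The group $T$ is not normal in $\calF_c$, so it is non-abelian. For large $p$, this excludes the groups left aside in~\ref{families}. It also excludes those of \ref{families}(c), as their Weyl groups have order prime to $p$. For the classical groups of Section~6, Proposition~\ref{classical large} gives (i).

In the situation of \ref{families}(a), we have $w\ge p$. So $2\,l(c)\,|\Out(L)|\le16\cdot8^w<p^w$, which gives (ii).

In the situation of \ref{families}(b), the groups $\SL_2(q)$ and $\mathrm{SU}_3(q)$ do not occur. Indeed, their Sylow $p$-subgroups are trivial intersection subgroups, so that $T$ would be normal in $\calF_c$. The group $\SL_3(q)$ gives (iii). In the other cases $12(r+1)f<q^{\max(1,r-2)}$, and we obtain (ii).
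\end{proof}

In case (iii), the number $l(c)$ can be as large as $p^{2f}-1$. So we need a finer estimate.

\begin{lemma}\label{SL3}
Let $p\ge13$ and $q=p^f$. Let $c$ be a block of positive defect of a central quotient $L$ of $\SL_3(q)$, and let $X\le\Out(L)_c\wr S_t$. Then $l(\IBr(c)^t,X)<q^{2t}$.
\end{lemma}
\begin{proof}
The simple $k\SL_3(q)$-modules are labelled by pairs of integers in $[0,q-1]$. Writing these in base $p$, we view the labels as functions from a set of $2f$ positions to $\{0,\dots,p-1\}$. Put $d=\gcd(3,q-1)$. The $d$ diagonal outer automorphisms fix all labels. The field and graph automorphisms form a group $C_f\times C_2$, which acts on the labels by permuting the positions regularly.

The modules in $c$ have the same central character, and the Steinberg module is not among them. If $d=3$, then $(q^2+2)/3$ labels have trivial central character, including that of the Steinberg module, and each of the other two central characters occurs $(q^2-1)/3$ times. So $d\,l(c)\le q^2-1$ in all cases.

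Put $\Omega=\IBr(c)^t$ and $n=2ft$. Let $Y\le S_n$ be the group induced by $X$ on the $n$ positions. The kernel of $X\to Y$ has order at most $d^t$, and it acts trivially on $\Omega$. Hence $l(\Omega,X)\le d^t\,\kk(\Omega,Y)$. By Lemma~\ref{perm}, it suffices to show that
$$d^t\,|\Omega^y|\,4^{\,n-\gamma(y)}<p^n\qquad\text{for all }y\in Y.$$
Both sides are products over the cycles of $y$ on the $t$ factors. Consider a cycle of length $r$. If $y$ is trivial on the corresponding $2fr$ positions, then $r=1$, and the contribution to the left side is $d\,l(c)<p^{2f}$. Otherwise $y$ fixes none of these positions, so it has $\gamma\le fr$ cycles on them. The contribution is then at most
$$3^rp^{\gamma}4^{2fr-\gamma}\le p^{2fr}\,3^r(4/p)^{fr}<p^{2fr}.$$
\end{proof}

\section{Bounding the number of simple modules}

For a group $G$, put $\mu(G)=|G:O_{p'}(Z(G))|$. Call a pair $(G,b)$ of a group and a block {\em reduced} if the following hold:
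\begin{itemize}
\item every block of a normal subgroup of $G$ covered by $b$ is $G$-stable;
\item $O_{p'}(G)\le Z(G)$;
\item for each component $L$ of $G$, the block of $L$ lying under $b$ has non-central defect groups.
\end{itemize}
The next reduction is standard in work on Donovan's conjecture.

\begin{lemma}\label{reduced}
If $(G,b)$ is not reduced, then there is a pair $(G^*,b^*)$ with $\mu(G^*)<\mu(G)$, such that $b$ and $b^*$ are Morita equivalent and have isomorphic defect groups.
\end{lemma}
\begin{proof}
If the first condition fails, use the Fong--Reynolds theorem. Otherwise, let $K$ be the product of $O_{p'}(G)$ and of the components whose blocks have central defect groups. The block of $K$ covered by $b$ is $G$-stable, and it has a central defect group $P$, so it is nilpotent. By the theorem of K\"ulshammer and Puig \cite{KP}, $b$ is Morita equivalent to a block $b^*$, with isomorphic defect groups, of a central $p'$-extension $G^*$ of a group of order $|P|\,|G:K|$. As $(G,b)$ is not reduced, we have $K\ne P\times O_{p'}(Z(G))$. So $\mu(G^*)<\mu(G)$.
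\end{proof}

\begin{nothing}\label{components}
Let $(G,b)$ be reduced, with defect group $D$, and put $Z=O_{p'}(G)$. For $K\unlhd G$, let $b_K$ be the unique block of $K$ covered by $b$. It has defect group $D\cap K$.

Let $L_1,\dots,L_t$ be a $G$-stable set of components, and let $c_i$ be the block of $L_i$ under $b$. Put
$$N=ZL_1\cdots L_t,\qquad c=b_N,\qquad T=D\cap N.$$
Then $\IBr(c)=\prod_i\IBr(c_i)$, and $T$ is a central product of defect groups $T_i$ of the $c_i$.

Let $M_0$ be the group of the elements of $G$ that normalize each $L_i$ and are inner on the block algebra of each $c_i$. Then $M_0\unlhd G$ and $N\le M_0\le G[c]$. The group $G/M_0$ has a normal subgroup that embeds in the solvable group $\prod_i\Gamma(L_i,c_i)$, with a quotient that embeds in $S_t$. By \ref{counting}(b) and Lemma~\ref{perm},
\begin{equation}\label{top}
l(c)\,l(G/M_0)\le\prod_{i=1}^t2\,l(c_i)\,|\Gamma(L_i,c_i)|_{p'}.
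\end{equation}
Finally, let $M\unlhd G$ with $N\le M\le M_0$. Let $\beta$ be the block given by Lemma~\ref{inner} for $b_M$. The map $\IBr(b_M)\to\IBr(c)$ is $G$-equivariant, and its fibres have size $l(\beta)$. So \ref{counting} gives
\begin{equation}\label{key}
l(b)\le l(\beta)\cdot l(\IBr(c),G/M)\le l(\beta)\,l(c)\,l(G/M).
\end{equation}
\end{nothing}

\begin{theorem}\label{odd}
There is an absolute constant $\kappa$ such that
$$l(b)\le p^{\kappa\,s(D)}$$
for every odd prime $p$, every finite group $G$, and every block $b$ of $kG$ with defect group $D$.
\end{theorem}
\begin{proof}
By Lemma~\ref{reduced}, we may assume that $(G,b)$ is reduced. We apply~\ref{components} to the set of all components of $G$. Put $s=s(D)$ and $Q=O_p(G)\le D$, so that $F^*(G)=QN$. Let $V$ be the direct sum of the composition factors of the $\FF_pG$-module $Q/\Phi(Q)$, and let $M=C_{M_0}(V)$. The group $M_0/M$ is faithful and completely reducible on $V$. So $l(M_0/M)\le|V|^{10}\le p^{10s}$, by \cite{LP}.

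The group $M/N$ is solvable. Indeed, $M/NC_M(N)$ embeds in $\prod_i\Out(L_i)$. The group $C_M(N)$ acts on $Q$ as a $p$-group, and the kernel of this action centralizes $F^*(G)$, so it is abelian. Hence $\beta$ is a block of a solvable group, and its defect groups are sections of $D$. By the theorem of Malle and Robinson for $p$-solvable groups \cite{MR}, we have $l(\beta)\le p^s$.

Put $\bar T_i=T_i/O_p(Z(L_i))\ne1$. The direct product of the $\bar T_i$ is a quotient of $T$, so $\sum_is(\bar T_i)\le s$. The group $O_p(Z(L_i))$ is generated by two elements, so $s(T_i)\le3s(\bar T_i)$. By Proposition~\ref{qs odd}, the right side of (\ref{top}) is at most $p^{3Cs}$. Now (\ref{key}) gives
$$l(b)\le l(\beta)\,l(M_0/M)\,l(c)\,l(G/M_0)\le p^{(11+3C)s}.$$
\end{proof}

\begin{theorem}\label{main}
There is an integer $p_0$ with the following property. Let $p\ge p_0$ be a prime for which AWC holds. Then
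$$l(b)\le p^{s(D)}-1$$
for every finite group $G$ and every block $b$ of $kG$ with defect group $D\ne1$. In particular, by \cite{OAI}, the Malle--Robinson conjecture holds for all primes $p\ge p_0$.
\end{theorem}
\begin{proof}
Let $p$ be large, and let $(G,b)$ be a counterexample with $\mu(G)$ minimal. A block of defect zero has one simple module. So every block $b'$ with defect group $D'$, of a group $G'$ with $\mu(G')<\mu(G)$, satisfies $l(b')\le p^{s(D')}$.

By Lemma~\ref{reduced}, the pair $(G,b)$ is reduced. Put $Z=O_{p'}(G)$ and $Q=O_p(G)$. A proper subgroup of $G$ containing $Z(G)$ has a smaller value of $\mu$. Hence Proposition~\ref{weights} shows that $O_p(\calF_b)$ is normal in $G$, that is,
$$O_p(\calF_b)=Q.$$

Suppose that $G$ has no component. Then $F^*(G)=Q\times Z$, and $Q\ne1$ because $D\ne1$. Put $V=Q/\Phi(Q)$. As $C_G(Q)\le Q\times Z$, and as $C_G(V)$ acts on $Q$ as a $p$-group, we have $C_G(V)=Q\times Z$. So $H=G/(Q\times Z)$ is faithful on $V$, and $O_p(H)=1$. The block of $Q\times Z$ covered by $b$ has one simple module. By \ref{counting}(b) and Proposition~\ref{linear},
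$$l(b)\le l(H)\le\kk(H)<|V|\le p^{s(D)},$$
a contradiction.

So $G$ has a component $L_1$. We apply~\ref{components} to the set of its conjugates. Lemma~\ref{Op}(i), used for $L_1\unlhd N$ and for $N\unlhd G$, shows that $O_p(\calF_{c_1})\le Q\cap L_1\le Z(L_1)$. Therefore Proposition~\ref{qs large} applies to $(L_1,c_1)$. In its case (i), put
$$M=M_0,\qquad\sigma=s(T_1/Z(T_1)).$$
In its cases (ii) and (iii), put
$$M=NC_G(N),\qquad\sigma=s(T_1).$$
Let $P=D\cap M$. We claim that
\begin{equation}\label{claims}
l(\IBr(c),G/M)<p^{t\sigma}\qquad\text{and}\qquad t\sigma+s(P/T)\le s(D).
\end{equation}

In case (i), the first inequality follows from (\ref{top}). By \ref{setting}(b) we have $P=TC_P(T)$. Hence
$$P/Z(T)\cong\prod_{i=1}^tT_i/Z(T_i)\times P/T,$$
which gives the second inequality.

In cases (ii) and (iii), the group $G/M$ embeds in $\Out(L_1)_{c_1}\wr S_t$, compatibly with its action on $\IBr(c)=\IBr(c_1)^t$. In case (ii) we get
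$$l(\IBr(c),G/M)\le\big(2\,l(c_1)\,|\Out(L_1)|\big)^t<p^{t\sigma}.$$
In case (iii), the first inequality follows from Lemma~\ref{SL3}. In both cases $Z(N)$ is a $p'$-group, and $M$ is a central product of $N$ and $C_G(N)$. So $P\cong T_1\times\dots\times T_t\times P/T$, which gives the second inequality. This proves (\ref{claims}).

The block $\beta$ in (\ref{key}) belongs to a central $p'$-extension $\hat M$ of $M/N$, and $\mu(\hat M)\le|M:N|<\mu(G)$. Its defect groups embed in $P/T$, so $l(\beta)\le p^{s(P/T)}$. By (\ref{key}) and (\ref{claims}),
$$l(b)<p^{s(P/T)+t\sigma}\le p^{s(D)}.$$
This contradiction proves the theorem.
\end{proof}

\begin{Remark}
{\rm (a)} The bound of Theorem~\ref{main} is optimal. The group $\FF_{p^s}\rtimes\FF_{p^s}^\times$ has a single block, with $p^s-1$ simple modules. Some restriction on $p$ is needed for the strict inequality: the principal $3$-block of $J_4$ has nine simple modules, and its defect groups are extraspecial of order $27$.

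\smallskip
{\rm (b)} Granting AWC, the two theorems together give $l(b)\le(Cp)^{s(D)}$ for all odd primes, with $C=p_0^{\kappa}$.
\end{Remark}

\section{Block functors and profinite groups}

In this section $p$ is odd. For $s\ge1$, put $\lambda(s)=p^s-1$ if $p\ge p_0$ and AWC holds for $p$, and put $\lambda(s)=p^{\kappa s}$ otherwise. By Theorems~\ref{odd} and~\ref{main}, a block whose defect groups have sectional rank at most $s$ has at most $\lambda(s)$ simple modules.

Let $\FF$ be an algebraically closed field of characteristic $0$. We use the notation of \cite{BY} for the block functor $\FF T^\Delta_{G,b}$ and the simple functors $S_{L,u,V}$. Part~(i) below replaces the factor $2|D|^2$ in the proof of \cite[Theorem~10.6]{BY} by one that does not depend on the order of $D$.

\begin{corollary}\label{functors}
Let $b$ be a block of $kG$ with defect group $D\ne1$, and put $s=s(D)$.

\smallskip
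{\rm (i)} The multiplicity of $S_{L,u,V}$ in $\FF T^\Delta_{G,b}$ is at most $\lambda(s)\,n_L\dim V$, where $n_L$ is the number of $\calF_b$-classes of injective homomorphisms $L\to D$.

\smallskip
{\rm (ii)} The number of ordinary irreducible characters in $b$ is at most $\lambda(s)$ times the number of $\calF_b$-classes of elements of $D$.
\end{corollary}
\begin{proof}
If $(P,e)$ is a $b$-Brauer pair, then the defect groups of $e$ embed in $D$, so $l(e)\le\lambda(s)$. By \cite[Theorem~8.22(b)]{BY}, the multiplicity in (i) is a sum of at most $n_L$ terms, each at most $l(e)\dim V$ for such a pair. By Brauer's formula, the number in (ii) is the sum of the $l(e)$ over the classes of subsections $(x,e)$ of $b$.
\end{proof}

Defect groups of blocks of profinite groups were introduced in \cite{FM}. Finiteness properties of these blocks, in particular for the defect group $\mathbb{Z}_p^n$, are studied in \cite{EM}. Recall that a pro-$p$ group has rank at most $r$ if each closed subgroup is topologically generated by $r$ elements. The pro-$p$ groups of finite rank are the $p$-adic analytic ones.

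\begin{corollary}\label{profinite}
Let $G$ be a profinite group, and let $b$ be a block of $k[[G]]$ with a defect group $D$ of rank at most $r$, where $r\ge1$. Then $b$ has at most $\lambda(r)$ simple modules.
\end{corollary}
\begin{proof}
Call two simple modules equivalent if they lie in the same block of some finite quotient of $G$. This is an equivalence relation. Each class defines a compatible family of central idempotents of the algebras $k[G/N]$, hence a central idempotent of $k[[G]]$. So the simple modules in $b$ form one class. Any finite set of them therefore lies in a single block $b_N$ of some finite quotient $G/N$.

By the definition of a defect group, the image of $b$ in $k[G/N]$ is a relative trace from $DN/N$. So is its summand $b_N$. Hence the defect groups of $b_N$ have sectional rank at most $r$, and $l(b_N)\le\lambda(r)$.
\end{proof}

\begin{thebibliography}{99}
\small
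\bibitem{Al} J.~L. Alperin, Weights for finite groups, {\em Proc. Sympos. Pure Math.} 47, Part~1 (1987), 369--379.
\bibitem{AKO} M. Aschbacher, R. Kessar and B. Oliver, {\em Fusion systems in algebra and topology}, Cambridge University Press, 2011.
\bibitem{BY} S. Bouc and D. Y\i lmaz, Diagonal $p$-permutation functors, semisimplicity, and functorial equivalence of blocks, {\em Adv. Math.} 411 (2022), 108799.
\bibitem{BF} R. Brauer and W. Feit, On the number of irreducible characters of finite groups in a given block, {\em Proc. Nat. Acad. Sci. U.S.A.} 45 (1959), 361--365.
\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, Generic blocks of finite reductive groups, {\em Ast\'erisque} 212 (1993), 7--92.
\bibitem{Ca} M. Cabanes, Unicit\'e du sous-groupe ab\'elien distingu\'e maximal dans certains sous-groupes de Sylow, {\em C. R. Acad. Sci. Paris} 318 (1994), 889--894.
\bibitem{CE94} M. Cabanes and M. Enguehard, On unipotent blocks and their ordinary characters, {\em Invent. Math.} 117 (1994), 149--164.
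\bibitem{CE} M. Cabanes and M. Enguehard, {\em Representation theory of finite reductive groups}, Cambridge University Press, 2004.
\bibitem{Da} E.~C. Dade, Block extensions, {\em Illinois J. Math.} 17 (1973), 198--272.
\bibitem{EM} F. Eisele and J.~W. MacQuarrie, Finiteness properties of profinite blocks and blocks with defect group $\mathbb{Z}_p^n$, arXiv:2609.32587.
\bibitem{En} M. Enguehard, Towards a Jordan decomposition of blocks of finite reductive groups, arXiv:1312.0106; revised version of {\em J. Algebra} 319 (2008), 1035--1115.
\bibitem{FS1} P. Fong and B. Srinivasan, The blocks of finite general linear and unitary groups, {\em Invent. Math.} 69 (1982), 109--153.
\bibitem{FS2} P. Fong and B. Srinivasan, The blocks of finite classical groups, {\em J. Reine Angew. Math.} 396 (1989), 122--191.
\bibitem{FM} R.~J. Franquiz Flores and J.~W. MacQuarrie, Block theory and Brauer's first main theorem for profinite groups, {\em Adv. Math.} 397 (2022).
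\bibitem{FG} J. Fulman and R. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, {\em Trans. Amer. Math. Soc.} 364 (2012), 3023--3070.
\bibitem{Ga} P.~X. Gallagher, The number of conjugacy classes in a finite group, {\em Math. Z.} 118 (1970), 175--179.
\bibitem{GH} M. Geck and G. Hiss, Basic sets of Brauer characters of finite groups of Lie type, {\em J. Reine Angew. Math.} 418 (1991), 173--188.
\bibitem{GM} R.~M. Guralnick and A. Mar\'oti, On the non-coprime $k(GV)$ problem, arXiv:1305.2725.
\bibitem{Ho} R. Hollenbach, {\em Quasi-isolated blocks and the Malle--Robinson conjecture}, Dissertation, TU Kaiserslautern.
\bibitem{Ke} T.~M. Keller, Fixed conjugacy classes of normal subgroups and the $k(GV)$-problem, arXiv:math/0504574.
\bibitem{KLLS} R. Kessar, M. Linckelmann, J. Lynd and J. Semeraro, Weight conjectures for fusion systems, {\em Adv. Math.} 357 (2019), 106825.
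\bibitem{KS} R. Kessar and R. Stancu, A reduction theorem for fusion systems of blocks, {\em J. Algebra} 319 (2008), 806--823.
\bibitem{KL} P. Kleidman and M. Liebeck, {\em The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.
\bibitem{KP} B. K\"ulshammer and L. Puig, Extensions of nilpotent blocks, {\em Invent. Math.} 102 (1990), 17--71.
\bibitem{LP} M.~W. Liebeck and L. Pyber, Upper bounds for the number of conjugacy classes of a finite group, {\em J. Algebra} 198 (1997), 538--562.
\bibitem{Li} M. Linckelmann, {\em The block theory of finite group algebras}, Vols. I and II, Cambridge University Press, 2018.
\bibitem{Ma} G. Malle, On a minimal counterexample to Brauer's $k(B)$-conjecture, {\em Israel J. Math.} 228 (2018), 527--556.
\bibitem{MR} G. Malle and G.~R. Robinson, On the number of simple modules in a block of a finite group, {\em J. Algebra} 475 (2017), 423--438.
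\bibitem{Mu} M. Murai, On blocks of normal subgroups of finite groups, {\em Osaka J. Math.} 50 (2013), 1007--1020.
\bibitem{Ol} J.~B. Olsson, {\em Combinatorics and representations of finite groups}, Vorlesungen aus dem Fachbereich Mathematik der Universit\"at Essen 20, 1993.
\bibitem{OAI} OpenAI, The Blockwise Alperin Weight Conjecture, preprint, September 2026, {\tt github.com/openai/math}.
\end{thebibliography}

\end{document}
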